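\documentclass[10pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\K}{\mathcal K}
\newcommand{\HH}{\mathcal H}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathbf E}
\newcommand{\B}{\mathbf B}
\newcommand{\I}{\mathbf I}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\les}{\lesssim}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Teukolsky on Kerr-de Sitter in the vanishing $\Lambda$ limit:\\ the full subextremal range}
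\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove energy, Morawetz and $r^p$-weighted estimates for the Teukolsky equation of any integer spin $s$ on Kerr-de Sitter, for every $|a|<M$ and all small $\Lambda>0$. They lose no derivatives and are uniform as $\Lambda\to0$. Fang, Szeftel and Touati obtained uniform estimates for $s=2$ and $|a|\ll M$. We also prove a uniform resolvent estimate down to $\Im\omega=-c\sqrt{\Lambda/3}$ for every $c<|s|+1$, and this range of $c$ is optimal. As applications we obtain mode stability, a single bound describing the passage from polynomial to exponential decay, and convergence to Kerr with a rate, uniformly in time.
\end{abstract}

\section{Introduction}

\subsection{The Kerr-de Sitter and Kerr black holes}

The Kerr-de Sitter metrics $\mathbf g_{M,a,\Lambda}$ solve $\mathbf{Ric}=\Lambda\mathbf g$. Throughout, $M>0$ and $|a|<M$ are fixed, and
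\[
\kappa=\sqrt{\Lambda/3},\qquad \Delta=(r^2+a^2)(1-\kappa^2r^2)-2Mr,\qquad r_+=M+\sqrt{M^2-a^2}.
\]
For small $\Lambda>0$ the event and cosmological horizons lie at the two largest roots of $\Delta$, namely $r_H=r_++O(\Lambda)\ge r_+$ and $r_c=\kappa^{-1}+O(1)$. The metric is close to Kerr only where $\kappa r\ll1$, so the limit $\Lambda\to0$ is singular.

\subsection{Black hole stability and the Teukolsky equations}

On Kerr, estimates for the Teukolsky equations were proved for $|a|\ll M$ in \cite{DHR,Ma} and for $|a|<M$ in \cite{SRT,Mil}. Nonlinear stability is now available in the full subextremal range \cite{HinK,Sze}.

On Kerr-de Sitter, nonlinear stability is known for slow rotation \cite{HV}, and in general conditionally on mode stability \cite{HPV}. For scalar fields, Hintz determined the quasinormal modes near the real axis for small $\Lambda$ \cite{HinS} and proved mode stability for all subextremal parameters \cite{HinM}. The latter paper lists nonzero spin as open; see \cite{CT} for partial results. Energy and Morawetz estimates for scalar fields at fixed $\Lambda$ are proved in \cite{Mav} assuming mode stability.

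The closest work is that of Fang, Szeftel and Touati \cite{FST}. They conjecture that perturbations of Kerr-de Sitter converge to perturbations of any subextremal Kerr black hole as $\Lambda\to0$. For $s=2$ and $|a|\ll M$ they prove $\Lambda$-uniform estimates for the Teukolsky equation, and convergence on compact sets. They also predict a change from polynomial to exponential decay at times of order $\Lambda^{-1/2}$.

\subsection{Rough statement of the results}

\begin{theorem}[Rough version of Theorem \ref{main}]
For every $|a|<M$ and $s\in\mathbb Z$, the Teukolsky equation satisfies energy, Morawetz and $r^p$-weighted estimates without loss of derivatives. They hold up to and across both horizons, with constants independent of small $\Lambda>0$.
\end{theorem}

\begin{theorem}[Rough version of Theorem \ref{gap} and Corollaries \ref{decay}, \ref{conv}]
Let $c<|s|+1$ and let $\Lambda$ be small. There are no modes with $\Im\omega\ge-c\kappa$. Weighted energies decay like an inverse power of $\tau$ times $e^{-2c\kappa\tau}$, uniformly in $\Lambda$. For $s=2$, solutions with the same data on Kerr and Kerr-de Sitter differ by $O(\Lambda)$ in a weighted energy norm, for all time.
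\end{theorem}

\begin{remark}
Our results are linear, and the nonlinear conjecture of \cite{FST} is not proved here. The smallness threshold for $\Lambda$ is not explicit. Our norms measure the Teukolsky field itself. Those of \cite{FST} measure the field together with its Chandrasekhar transform, so the two families are of the same type but not equivalent. We do not revisit the estimate of \cite{FST} in the external region $\{\tau<0\}$, which involves only large $r$.
\end{remark}

\subsection{Sketch of the proof}

We do not use a Regge-Wheeler equation. In the variable $x=1/r$ the Teukolsky operator has the same form near both horizons, and its coefficients are smooth down to $x=\Lambda=0$. The redshift and $r^p$ multipliers \cite{DR} then reduce all estimates to a compact range of $r$.

There we argue by contradiction along a sequence $\Lambda\to0$, in the manner of \cite{Bur}. At bounded frequency the limit is a mode on Kerr, and it vanishes by Whiting's theorem. At unbounded frequency the limit is a semiclassical measure on Kerr. The weighted norms prevent this measure from charging rays that come from either end. Only the trapped set remains.

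At the trapped set we use that superradiant frequencies are not trapped \cite{DRS}, and that the spin term of the equation vanishes there \cite{Mil}. The spin term can therefore be cancelled by a frequency-dependent Morawetz multiplier of the kind used in \cite{TT}. This gives the estimates without loss. For the spectral gap we commute with an operator whose symbol vanishes on the unstable manifold, an idea taken from Dyatlov \cite{Dya} and Mavrogiannis \cite{Mav}. The constant $|s|+1$ comes from a second limit, on de Sitter space; the use of Kerr and de Sitter as two model problems follows \cite{HinS}.

\subsection{Organization of the article}

Section \ref{s2} sets up the equation and Section \ref{s3} states the results. Section \ref{s4} treats the two ends and Section \ref{s5} the limit $\Lambda\to0$. Theorem \ref{gap} is proved in Section \ref{s6}, Theorem \ref{main} in Sections \ref{s7} and \ref{s8}, and the corollaries in Section \ref{s9}.

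\section{The Teukolsky equation in Kerr-de Sitter}\label{s2}

\subsection{The equation}

In Boyer-Lindquist coordinates let $z=\cos\theta$, $\Xi=1+\kappa^2a^2$, $\Delta_z=(1-z^2)(1+\kappa^2a^2z^2)$, and
\[
\K=\Xi\big((r^2+a^2)\p_t+a\p_\phi\big),\qquad \HH=\Xi\big(a(1-z^2)\p_t+\p_\phi\big).
\]
A prime on a vector field means that its coefficients are differentiated. The Teukolsky equation for a function $u$ of spin weight $s\in\mathbb Z$ is $Tu=0$, where
\begin{align*}
T&=\p_r\Delta\p_r-\Delta^{-1}\big(\K-\tfrac s2\Delta'\big)^2-2s\K'+\tfrac{2s^2+1}6\Delta''-\A,\\
-\A&=\p_z\Delta_z\p_z+\Delta_z^{-1}\big(\HH-\tfrac{is}2\Delta_z'\big)^2+2is\HH'+\tfrac{2s^2+1}6\Delta_z''.
\end{align*}
The ansatz $u=\Delta^{s/2}R(r)S(\theta)e^{-i\omega t+im\phi}$ gives the separated equations of \cite{STU}. For $s=2$, $\Delta^{-1}u$ represents the tensor $A$ of \cite{FST} in the outgoing principal frame.

Let $\nabla$ and $\Delta_{\Sp}$ be the spin-weighted connection and Laplacian. The eigenvalues of $-\Delta_{\Sp}$ are $\ell(\ell+1)-s^2\ge|s|$, for $\ell\ge|s|$. We write $\Omega$ for any generator of rotations, and $Z$ for either $\p_t$ or $\Omega$. The first two terms of $-\A$ equal $\dv\D$, where
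\[
\D w=\big(\Delta_z^{1/2}\p_zw,\ \Delta_z^{-1/2}(\HH-\tfrac{is}2\Delta_z')w\big)
\]
is a smooth horizontal gradient. Schematically, with smooth coefficients,
\begin{equation}\label{hor}
\D=\nabla+O(1)\p_t+O(\kappa^2)Z^{\le1},\qquad \dv\D=\Delta_{\Sp}+O(1)\p_tZ^{\le1}+O(\kappa^2)Z^{\le2}.
\end{equation}

\subsection{The trapped set}

For real $(\sigma,m)$ put $K=\Xi(\sigma(r^2+a^2)-am)$ and $H=\Xi(a\sigma(1-z^2)-m)$. The principal symbol of $T$ is
\[
p=-\Delta\xi_r^2+K^2/\Delta-\lambda,\qquad \lambda=\Delta_z\xi_z^2+H^2/\Delta_z,
\]
and $\lambda$ is conserved by the Hamilton field $H_p$. Set $W=2K'\Delta-K\Delta'$ and $Q=\p_\sigma p=-H_pt$. Note that $(K^2/\Delta)'=KW/\Delta^2$.

\begin{lemma}\label{trap}
Let $\Lambda=0$ and $\C=\{\sigma\ne0,\ am/\sigma<r_+^2+a^2\}$.
\begin{enumerate}
\item On $\C$ we have $\sigma K>0$ for $r\ge r_+$ and $\sigma Q>0$ for $r>r_+$. The function $W$ has a unique zero $r_0>r_+$. It is simple, and is the minimum of $K^2/\Delta$.
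\item There is a closed cone $\C_0\subset\C\cup\{0\}$ with the following property. Followed to the past, each null bicharacteristic in $\{r>r_+\}$ tends to $r_+$ with $K(r_+)\neq0$, or tends to $\infty$ with $\sigma\ne0$, or has $(\sigma,m)\in\C_0$, $\lambda=(K^2/\Delta)(r_0)$ and $r\to r_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu=am/\sigma$ and $\mathfrak n(r)=r^2+a^2-2r\Delta/(r-M)$. Then $W=2\sigma(r-M)(\nu-\mathfrak n)$, $\mathfrak n(r_+)=r_+^2+a^2$, and
\[
\mathfrak n'=-2(r-M)-2M(M^2-a^2)(r-M)^{-2}<0.
\]
Also $Q/2\sigma=(r^2+a^2)(r^2+a^2-\nu)/\Delta+\nu-a^2(1-z^2)$ decreases in $\nu$ and is positive at $\nu=r_+^2+a^2$. This proves the first claim. Outside $\C$, either $W$ has no zero in $r>r_+$, or $K\equiv0$ and there are no null covectors.

Along a bicharacteristic, $(H_pr)^2=4(K^2-\lambda\Delta)$ and $aH=K-\sigma(r^2+a^2z^2)$. If $\sigma=0$, or if $K$ vanishes somewhere in $[r_+,\infty)$, then $H\neq0$ and so $\lambda>0$. Hence the orbit avoids the zeros of $K$, and it can reach an end only as stated. Since $K^2/\Delta$ has no local maximum, the only other possibility is $r\to r_0$ with $\lambda=(K^2/\Delta)(r_0)$. In that case, at $r=r_0$ and for some $z$,
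\[
|K-\sigma(r^2+a^2z^2)|\le|aK|\Delta^{-1/2},\qquad K=2\sigma r\Delta/(r-M).
\]
This fails if $r_0$ is large or close to $r_+$. So $\nu$ stays in a compact subset of $(-\infty,r_+^2+a^2)$, and $H^2\le\lambda$ gives $|m|\les|\sigma|$.
\end{proof}

Fix closed cones $\C_1,\C_2\subset\C\cup\{0\}$, each a conic neighborhood of the previous one. Fix a symbol $0\le\vartheta(\sigma,m)\le1$ of order zero, supported in $\C_2\cap\{|\sigma|\ge\frac12\}$ and equal to $1$ on $\C_1\cap\{|\sigma|\ge1\}$. Fix compact intervals $I\Subset I'\subset(r_+,\infty)$ such that $r_0$ is interior to $I$ on $\C_2$. For small $\Lambda$ the zero $r_0$ persists. With $\varrho=r-r_0$, we then have on $I'\times\C_2$
\begin{equation}\label{signs}
\sigma K\simeq\sigma^2,\qquad\sigma Q\simeq\sigma^2,\qquad\sigma\varrho W\simeq\sigma^2\varrho^2,\qquad|m|\les|\sigma|.
\end{equation}

\subsection{Global coordinates}

Choose $\epsilon(r)\in[-1,1]$ equal to $1$ up to a radius slightly above $r_+$, to $0$ near $I'$, and to $-1$ for large $r$. Choose $\varpi(r)>0$ equal to $1$ up to a radius beyond $I'$, and to $r^{2s+1}$ for large $r$. As in \cite{FST}, define
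\[
d\tau=dt+\epsilon\,\Xi\Big(\frac{r^2+a^2}\Delta-\frac{M^2}{r^2}\Big)dr,\qquad d\varphi=d\phi+\epsilon\frac{\Xi a}\Delta dr,
\]
with $(\tau,\varphi)=(t,\phi)$ on $I'$. Our unknown is $\psi=\varpi\Delta^{\epsilon s/2}u$, and $P$ denotes the correspondingly conjugated operator $T$. We put $x=1/r$ and $\mathsf D=x^4\Delta$, and work on $\mathbb R_\tau\times X$, where
\[
X=\{(1-\delta_H)r_H\le r\le(1+\delta_H)r_c\}\times\Sp
\]
and $\delta_H\ge0$ is small. Thus $x\ge\kappa/2$ on $X$. The boundaries are null if $\delta_H=0$ and spacelike otherwise.

\begin{lemma}\label{form}
Near the event horizon let $(y,D,\varsigma)=(r,\Delta,-s)$. For large $r$ let $(y,D,\varsigma)=(x,\mathsf D,s)$, and replace $\K,K$ by $x^2\K,x^2K$. Put $L=\p_y-\Xi M^2|dx/dy|\p_\tau$. Then at both ends, with primes denoting $\p_y$,
\begin{equation}\label{nf}
P=DL^2+\big((1+\varsigma)D'+2\K\big)L+(1+2\varsigma)\K'+\tfrac16(1+\varsigma)(1+2\varsigma)D''-\A.
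\end{equation}
\end{lemma}

\begin{proof}
Near the event horizon the conjugation replaces $\p_r$ by $L+\Delta^{-1}(\K-\frac s2\Delta')$, which gives \eqref{nf}. The same computation in outgoing coordinates shows that $T$, acting on $R=\Delta^{-s/2}u$, has the form \eqref{nf} with data $(r,\Delta,-\K,s)$. The substitution $r=1/x$, $R=x^{2s+1}\psi$ preserves this form and changes the data to $(x,x^4\Delta,x^2\K,s)$. This is checked directly when $\Delta$ and $R$ are powers of $r$, which suffices by linearity.
\end{proof}

In particular the coefficients of $P$ are smooth in $(x,\Lambda)$ up to $x=\Lambda=0$. Its principal part is uniformly Lorentzian, and $d\tau$ has squared norm at most $a^2-M^2<0$.

Put $\Box=LDL+2\K L+\K'+\dv\D$. Since $D$ is quartic and $\K$ is quadratic in $y$, differentiating \eqref{nf} gives
\begin{equation}\label{comm}
L^jP=\big(\Box+(\varsigma+j)(D'L+2\K')+2is\HH'+V_j\big)L^j+O(1)Z^{\le1}L^{j-1}+O(1)L^{j-2}.
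\end{equation}
Terms with negative powers of $L$ are absent. The functions $V_j$ are smooth, and at the far end
\begin{equation}\label{far}
\begin{gathered}
V_j=(s+j)(s+j+1)-s^2+O(x),\qquad D=x^2-\kappa^2+O(x^3),\qquad D'=2x+O(x^2),\\
\K=\p_\tau+O(x^2)Z,\qquad\K'=O(x)Z.
\end{gathered}
\end{equation}

\subsection{A commutator adapted to trapping}

We write $\omega=\sigma+i\gamma$ and $P(\omega)=e^{i\omega\tau}Pe^{-i\omega\tau}$. Let $\Gamma_+$ be the union of the bicharacteristics with given $(\sigma,m)$ that tend to $r_0$ in the past, and let $\Gamma=\Gamma_+\cap\{r=r_0\}$.

\begin{lemma}\label{G}
Let $(\sigma,m)\in\C_1$, $|\sigma|\ge1$, and let $\gamma$ be bounded. There are real functions $\xi_+(x),B(x)=O(\sigma)$ such that $G=\p_x-i\xi_+$ satisfies, on the azimuthal mode $m$,
\[
GP(\omega)=P^\sharp(\omega)G+O(\sigma),\qquad P^\sharp(\omega)=P(\omega)+\mathsf D'G+iB'+O(1).
\]
Here the $O$-terms are functions of $x$, and all bounds persist under differentiation. The symbol of $G$ vanishes on $\Gamma_+$, and $\sigma B'\gtrsim\sigma^2$ at $r_0$.
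\end{lemma}

\begin{proof}
Write $P(\omega)=\mathsf D\p_x^2+(iA_1+O(1))\p_x+A_2+O(\sigma)-\A(\omega)$. Here $A_1,A_2$ are real and homogeneous of degrees $1,2$ in $(\sigma,m)$, and $\A(\omega)$ is independent of $x$. Let $\lambda_0=(K^2/\Delta)(r_0)$. The discriminant of $-\mathsf D\xi^2-A_1\xi+A_2=\lambda_0$ is $4x^4(K^2-\lambda_0\Delta)$. By Lemma \ref{trap} and perturbation, it is uniformly positive on $X$ apart from a nondegenerate double zero at $1/r_0$.

Let $B$ be its smooth square root with $\sigma(x-1/r_0)B\ge0$, and set $\xi_+=(B-A_1)/2\mathsf D$. Near both ends $B$ and $A_1$ have the same sign, so $\xi_+=2(A_2-\lambda_0)/(A_1+B)$ is smooth there. On $\{\xi=\xi_+,\ \lambda=\lambda_0\}$ we have $dx/d\tau=B/Q$ over $I'$, so this set is $\Gamma_+$. Finally
\[
P(\omega)=\mathsf DG^2+(iB+O(1))G+\lambda_0+O(\sigma)-\A(\omega),
\]
and we apply $G$.
\end{proof}

\section{Main theorems}\label{s3}

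\subsection{Norms}

Call $(n,k,\beta)$ \emph{admissible} if $n,k\ge0$ are integers and
\[
0\le s+n\le|s|,\qquad k\ge\max(s,n),\qquad0<\beta<4(s+n)+2.
\]
For $s\ge0$ this forces $n=0$. Put $\beta_j=\beta+2\max(j-n,0)$. On a slice $\{\tau\}\times X$, with measure $dx\,d\Sp$, define
\begin{align*}
\|\psi\|_{k,\beta}^2&=\sum_{i+j\le k}\int x^{\beta_j-1}|Z^i\p_x^j\psi|^2,\qquad
\E^k_\beta[\psi]=\sum_{i+j\le k+1}\int x^{\beta_{j-1}}|Z^i\p_x^j\psi|^2,\\
\B^k_\beta[\psi]&=\|\psi\|^2_{k+1,\beta;\,r\notin I}+\|\psi\|^2_{H^k(I)}+\|\p_r\psi\|^2_{H^k(I)},\\
\mathbf F^k_\beta[\psi]&=\sum_{i+j\le k}\int_{\p X}x^{\beta_j}\big(|\mathsf D||Z^i\p_x^{j+1}\psi|^2+|Z^{\le i+1}\p_x^j\psi|^2\big)\,d\Sp.
\end{align*}
For an interval $J$, the norm $H^k(J)$ is taken over $J\times\Sp$ and includes $\tau$-derivatives. Near the ends, $\p_x$ may be replaced by $L$. At frequency $\omega$, a norm of a function $v$ on $X$ means that norm of $e^{-i\omega\tau}v$ at $\tau=0$.

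For $s=2$ and $\beta=2-p$, the field $\psi$ is $r^5A$ for large $r$, and $\E^0_\beta$ is the energy with weight $r^p$ on the outgoing derivative. The admissible range is $-8<p<2$. Remark \ref{unw} adds the unweighted energy.

\subsection{Precise statement of the main theorems}

Fix $M>0$, $|a|<M$, $s\in\mathbb Z$ and an admissible triple. Each statement below holds for $\Lambda\in(0,\Lambda_0]$ and $\delta_H\in[0,\delta_0]$. The numbers $\Lambda_0,\delta_0>0$ and all implicit constants depend only on the fixed parameters of the statement. In particular they do not depend on $\Lambda$.

\begin{theorem}\label{main}
Every smooth solution of $P\psi=F$ on $\{\tau\ge0\}$ satisfies
\[
\sup_{\tau\ge0}\E^k_\beta[\psi]+\int_0^\infty\big(\B^k_\beta[\psi]+\mathbf F^k_\beta[\psi]\big)d\tau\les\E^k_\beta[\psi](0)+\int_0^\infty\|F\|_{k+1,\beta}^2\,d\tau.
\]
\end{theorem}

\begin{theorem}\label{gap}
Let $0<c<|s|+1$ and $\gamma_0>0$, and let $k$ be large in terms of $s,n,\beta,c$. Then all smooth $v$ satisfy
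\begin{equation}\label{res}
\|v\|_{k+1,\beta}\les\|P(\omega)v\|_{k+1,\beta},\qquad-c\kappa\le\Im\omega\le\gamma_0.
\end{equation}
There is no nonzero smooth solution $e^{-i\omega\tau}v$ of $P\psi=0$ with $\Im\omega\ge-c\kappa$. For $c=|s|+1$, the estimate \eqref{res} does not hold uniformly in $\Lambda$.
\end{theorem}

\subsection{Decay and the vanishing $\Lambda$ limit}

\begin{corollary}\label{decay}
Let $0<c<|s|+1$ and $\beta\le\beta'<4(s+n)+2$. There is $k'\geq k$ such that solutions of $P\psi=0$ satisfy
\[
\E^k_{\beta'}[\psi](\tau)\les(1+\tau)^{-(\beta'-\beta)}e^{-2c\kappa\tau}\,\E^{k'}_\beta[\psi](0).
\]
\end{corollary}

\begin{corollary}\label{conv}
Let $\psi^0$ solve the Teukolsky equation on Kerr, with data $(\psi_0,\psi_1)$ on $\{\tau=0\}$ that are smooth up to $x=0$. Let $\psi^\Lambda$ be the solution on Kerr-de Sitter with the restricted data. If $0<\theta\le1$ and $4\theta<\beta$, then
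\[
\sup_{\tau\ge0}\E^k_\beta[\psi^\Lambda-\psi^0]^{1/2}\les\Lambda^\theta\|(\psi_0,\psi_1)\|_{H^{k+4}\times H^{k+3}},
\]
where the Sobolev norms are those of the compactified slice.
\end{corollary}

\section{Redshift and $r^p$-weighted estimates}\label{s4}

\begin{proposition}\label{ends}
There is a compact interval $J$, with $I'\subset J\subset(r_+,\infty)$, such that
\begin{equation}\label{e1}
\E^k_\beta(\tau_2)+\int_{\tau_1}^{\tau_2}\big(\|\psi\|_{k+1,\beta}^2+\mathbf F^k_\beta\big)\les\E^k_\beta(\tau_1)+\int_{\tau_1}^{\tau_2}\big(\|P\psi\|_{k,\beta}^2+\|\psi\|^2_{H^{k+1}(J)}\big).
\end{equation}
The same holds for $P+\mathsf D'\p_x+b_1(x)\p_\tau+b_0(x)$ with $b_0,b_1$ bounded in $C^\infty$, provided $\beta$ is replaced by $\beta+2$ and $\|\psi\|_{k,\beta+2}^2$ is added to the last integrand.
\end{proposition}

By Gronwall's inequality, the $H^{k+1}(J)$ term can be dropped from \eqref{e1} on time intervals of bounded length. We call this the \emph{local estimate}. It shows that $\E^k_\beta$ grows at most exponentially, at a rate independent of $\Lambda$.

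\subsection{The multiplier identity}

Let $V_0,\varsigma$ be real constants, and let $f,g$ be functions of $y$. Let $\mathbf J$ be the energy current of $\Box+V_0$ for the multiplier $N=fL-g\K$. The Leibniz rule gives
\[
\Re\big((\Box+\varsigma D'L+V_0)w\cdot\overline{Nw}\big)=\dv\mathbf J+\mathbf K,
\]
where, with $\mathfrak e=|\D w|^2-V_0|w|^2$,
\begin{align*}
\mathbf K={}&\big((\varsigma+\tfrac12)fD'-\tfrac12f'D\big)|Lw|^2+\tfrac12f'\mathfrak e+g'|\K w|^2\\
&+(g'D-\varsigma gD')\Re(Lw\,\overline{\K w})+\Re\big((fLw+gDLw+g\K w)\overline{\K'w}\big).
\end{align*}
The outgoing flux through the boundary is
\[
-\mathbf J^y=\tfrac12f(\mathfrak e-D|Lw|^2)+g|\K w|^2+gD\Re(Lw\,\overline{\K w}).
\]
The squared length of $N$ is $-2fg-g^2D$. Where $N$ is timelike, $\mathbf J^\tau$ is coercive in the first derivatives of $w$.

For $w$ vanishing for large $x$ and $\beta>0$, we also use Hardy's inequality
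\begin{equation}\label{hardy}
x^\beta|w|^2\big|_{x=\min x}+\int x^{\beta-1}|w|^2dx\les\int x^{\beta+1}|\p_xw|^2dx.
\end{equation}

\begin{lemma}\label{rp}
Let $0<\beta<4\varsigma+2$ and $V_0\le|s|$. Let $w$ be supported in $\{x\le x_0\}$ with $x_0$ small, and suppose
\[
(\Box+\varsigma D'L+V_0)w=F+O(1)\p_\tau w+O(x)Z^{\le1}w.
\]
Then \eqref{e1} holds for $w$ with $k=n=0$, with $F$ in place of $P\psi$, and without the $J$ term. The constant is independent of $x_0$. If moreover $2\varsigma+1-\beta/2>8c$ and $w$ has frequency $\omega$ with $\gamma\ge-c\kappa$, then $\|w\|_{1,\beta}\les\|F\|_{0,\beta}$.
\end{lemma}

\begin{proof}
Take $f=x^\beta$ and $g=Ax^\beta$. Let $\mathfrak b=x^{\beta+1}|Lw|^2+x^{\beta-1}|Z^{\le1}w|^2$. By \eqref{far},
\[
\mathbf K\ge\big(2\varsigma+1-\tfrac\beta2\big)x^{\beta+1}|Lw|^2+\tfrac\beta2x^{\beta-1}\big(\mathfrak e+2A|\p_\tau w|^2\big)-C_Ax\,\mathfrak b.
\]
By \eqref{hor} and $V_0\le|s|$, for each small $\delta>0$ we have
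\[
\int_{\Sp}\mathfrak e\ge\int_{\Sp}\Big(\delta|\nabla w|^2-C(\delta+x^2)|w|^2-C_\delta|\p_\tau w|^2\Big).
\]
The $O$-terms, multiplied by $Nw$, are at most $\delta x^{\beta+1}|Lw|^2+C_\delta x^{\beta-1}|\p_\tau w|^2+C_Ax\,\mathfrak b$.

Choose $\delta$ small, then $A$ large, then $x_0$ small. By \eqref{hardy}, the bulk and boundary terms together control $\|w\|^2_{1,\beta}+\mathbf F^0_\beta[w]$; here we use $D\le0$ on the boundary. The field $x^{-\beta}N$ is uniformly timelike, and $\int x^\beta|w|^2\les x_0^2\int x^\beta|\p_xw|^2$. Hence $\int\mathbf J^\tau\simeq\E^0_\beta[w]$. The Cauchy-Schwarz inequality handles $F$.

At frequency $\omega$ the energy contributes $2\gamma\int\mathbf J^\tau$. For $\gamma<0$ this is absorbed, because $\mathbf J^\tau\le2x^\beta|Lw|^2+C_Ax^\beta|Z^{\le1}w|^2$ and $\kappa\le2x$.
\end{proof}

\subsection{Proof of Proposition \ref{ends}}

We use a partition of unity in $r$. The standard energy estimate handles the middle piece, and all cutoff errors are supported in a compact interval $J$.

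\emph{The far end.} Let $\psi$ be supported in $\{x\le x_0\}$. We apply Lemma \ref{rp} with weight $\beta_j$ to $w=\p_\tau^{i_1}\Omega^{i_2}L^j\psi$, where $i=i_1+i_2$ and $i+j\le k$. Call a source term \emph{small} if its squared norm is $\les x_0^2\|\psi\|_{k+1,\beta}^2$. By \eqref{hardy}, the term $Z^{i'}L^{j'}\psi$ is small whenever $j'<n$ and $i'+j'\le k$. Three kinds of terms arise.

\begin{enumerate}
\item The last two terms of \eqref{comm} are small. For $j\le n$ this was just observed, and for $j>n$ it follows from $\beta_j=\beta_{j-1}+2$.
\item By \eqref{hor} and \eqref{far}, commutation with $\Omega$ produces the small terms $O(x)Z^{\le i+1}L^j\psi$ and $O(x^2)Z^{\le i}L^{j+1}\psi$. It also produces $Z^{\le1}\p_\tau^{i_1+1}\Omega^{\le i_2-1}L^j\psi$, which is controlled by the estimates with smaller $i_2$.
\item For $(i,j)=(0,n)$ we take $\varsigma=s+n$ and $V_0=\varsigma(\varsigma+1)-s^2\le|s|$. For the other pairs with $j\ge n$ we take $\varsigma=s+j$ and $V_0=0$. This leaves a source $O(1)w$, which is controlled by the estimate with one $Z$ removed or, if $i=0$, with one $L$ removed. For $j<n$ we take $\varsigma=s+n$ and $V_0=0$. This leaves $O(x)Lw+O(1)w$, which is small.
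\end{enumerate}
In each case $\beta_j<4\varsigma+2$. We induct on $i_2$ and, for fixed $i_2$, on $i+j$. Then we sum and absorb the small terms.

\emph{The event horizon.} Let $\psi$ be supported in $\{|r-r_H|\le y_0\}$. Take $V_0=0$ and $f=g=1+A(r-r_H)$. Note that $\Delta'(r_H)\gtrsim1$ because $|a|<M$. If $\varsigma\ge0$, $A$ is large, and then $y_0$ is small, we get
\[
\mathbf K\gtrsim|Lw|^2+A|Zw|^2-C_A|w|^2.
\]
This absorbs sources of the form $O(1)Z^{\le1}w+O(\Delta)Lw$, since lower order terms gain a factor $y_0^2$ by Poincar\'e's inequality.

Apply this to $w=Z^iL^j\psi$ with $i+j=k$. For $j=k$ the effective value of $\varsigma$ in \eqref{comm} is $k-s\ge0$. For $j<k$ we take $\varsigma=0$. This leaves $O(1)Z^iL^{j+1}\psi$, which is controlled by the estimates with $j+1$. Commutation with $\Omega$ gives terms of the same kind, terms with fewer $\Omega$, terms of lower order, and terms with a factor $\kappa^2$. We conclude by descending induction on $j$ and, for fixed $j$, ascending induction on $i_2$.

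\emph{The modified operator.} At both ends $\mathsf D'\p_x=D'L+O(1)\p_\tau$, with an extra term $O(\Delta)L$ at the event horizon. So $\varsigma$ increases by one, which permits the weight $\beta+2$. We take $V_0=0$ throughout, since lower order terms are now allowed on the right. \qed

\subsection{Estimates at fixed frequency}

\begin{proposition}\label{endsf}
Let $0<c<|s|+1$, let $k$ be large, and let $-c\kappa\le\gamma\le\gamma_0$. Then
\begin{align}
\|v\|_{k+1,\beta}&\les\|P(\omega)v\|_{k,\beta}+\|v\|_{H^{k+1}(J)},\label{e2}\\
\|v\|_{k+1,\beta+2}&\les\|P^\sharp(\omega)v\|_{k,\beta+2}+\|v\|_{H^{k+1}(J)}+\|v\|_{k,\beta+2}.\label{e3}
\end{align}
\end{proposition}

\begin{proof}
Apply Proposition \ref{ends} to $e^{-i\omega\tau}v$. Let $\tau_1\to-\infty$ if $\gamma>0$, and $\tau_2\to\infty$ otherwise. This gives the square of \eqref{e2} with an extra term $\kappa\E^k_\beta[v]$ on the right.

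Suppose that \eqref{e2} fails along a sequence $\Lambda\to0$, with $\|v\|_{k+1,\beta}=1$ and the right side tending to zero. It suffices to show $\kappa\E^k_\beta[v]\to0$. The terms with $j\le n$ are $O(\kappa)$. The others carry a factor $\kappa/x$ relative to the norm, so we only need them to tend to zero on $\{x\le R\kappa\}$ for each fixed $R$.

Put $\mathsf x=x/\kappa$, $V=\kappa^{\beta/2}L^nv$, $\varsigma=s+n$ and $q=k+1-n$. Then $\int\mathsf x^{\beta-1}|V|^2d\mathsf x\les1$, and $V$ is bounded in $H^q$, with respect to $\p_{\mathsf x}$ and $Z$, on bounded intervals. We must show
\begin{equation}\label{goal}
Z^i\p_{\mathsf x}^jV\to0\ \text{ in }L^2\text{ on bounded intervals},\qquad j\ge1,\quad i+j\le q.
\end{equation}

\emph{Step 1: $\p_{\mathsf x}V\to0$.} By \eqref{comm} with $j=n$,
\begin{equation}\label{dS}
(\mathsf x^2-1)V''+\Big(2(\varsigma+1)\mathsf x-\frac{2i\omega}\kappa\Big)V'+\big(\Delta_{\Sp}+\varsigma(\varsigma+1)-s^2\big)V=O(1)\p_\tau Z^{\le1}V+o(1).
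\end{equation}
The terms containing $L^{j}v$ with $j<n$ are $o(1)$ here, by \eqref{hardy} with a slightly smaller exponent. If $|\omega|/\kappa\to\infty$, then \eqref{dS} gives $V'\to0$ at once.

Otherwise we may assume $\omega/\kappa\to\hat\omega$, with $\Re(i\hat\omega)\le c$. Then $V$ converges locally in $H^{q-1}$ to an $H^q$ solution of the homogeneous equation. Consider its component on a spherical harmonic of degree $\ell\ge|s|\ge\varsigma$. The indicial roots at $\mathsf x=1$ are $0$ and $i\hat\omega-\varsigma$, so this component is smooth when $q$ is large. Each differentiation of the equation raises $\varsigma$ by one. Hence the derivative $U$ of order $\ell-\varsigma+1$ solves
\[
(\mathsf x^2-1)U'+\big(2(\ell+1)\mathsf x-2i\hat\omega\big)U=0.
\]
Nonzero solutions have size $|\mathsf x-1|^{\Re(i\hat\omega)-\ell-1}$ near $\mathsf x=1$, and so are unbounded, because $c<|s|+1$. Thus $U=0$ and the component is a polynomial. It vanishes because $\int\mathsf x^{\beta-1}|V|^2<\infty$.

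By interpolation, \eqref{goal} now holds for $i+j<q$.

\emph{Step 2: $\p_{\mathsf x}^qV\to0$.} Apply the last statement of Lemma \ref{rp} to $L^k$ of a cutoff of $v$, with $\varsigma=s+k$, $V_0=0$ and weight $\beta_k-1$. Its hypothesis holds for large $k$. After multiplication by $\kappa$ we obtain, near the far end,
\[
\kappa\int x^{\beta_k}|L^{k+1}v|^2\les\int\frac\kappa x\,x^{\beta_k-1}|L^kv|^2+o(1).
\]
The right side tends to zero by Step 1.

\emph{Step 3.} On the harmonic of degree $\ell$ put $\rho=1+|\omega|+\ell$. For $\rho\ge R$, interpolation on a bounded interval gives
\[
\rho^{q-j}\|\p_{\mathsf x}^jV\|\les R^{-j}\rho^q\|V\|+R^{q-j}\|\p_{\mathsf x}^qV\|.
\]
For $\rho\le R$ we use Step 1. Letting $R\to\infty$ proves \eqref{goal}.

The proof of \eqref{e3} is the same. Step 1 is not needed, because the lower order norm tends to zero by assumption.
\end{proof}

\section{The limiting problem on Kerr}\label{s5}

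In this section we consider sequences, whose index is suppressed, with the following properties:
\begin{itemize}
\item $\Lambda\to0$, $\gamma$ converges to a nonnegative limit, and $\p_\varphi v=imv$;
\item $\B^k_\beta[v]\les1$, and $P(\omega)v\to0$ in $H^k(J)$ for every compact $J\subset(r_+,\infty)$.
\end{itemize}
We pass to subsequences freely. For large $C$, the operator $P(\omega)+C(\p_\varphi-im)^2$ is elliptic on $J\times\Sp$, and it acts on $v$ as $P(\omega)$ does.

\subsection{Bounded frequencies}

We use mode stability for Kerr, due to Whiting \cite{Whi} and, on the real axis, to Shlapentokh-Rothman and Andersson--Ma--Paganini--Whiting \cite{SR,AMPW}. The following form is \cite[Theorem 1.1]{TdC}.

\begin{theorem}\label{whiting}
Let $\Lambda=0$, $|a|<M$, $\Im\omega\ge0$ and $\omega\ne0$. There is no nonzero separated solution of $Tu=0$ for which $\psi$ is smooth at $r=r_+$ and $R\sim Ce^{i\omega r}r^{2iM\omega-2s-1}$ as $r\to\infty$.
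\end{theorem}

\begin{lemma}\label{low}
If $(\omega,m)$ is bounded, then $v\to0$ in $H^{k+1}(J)$ for every compact $J\subset(r_+,\infty)$.
\end{lemma}

\begin{proof}
By ellipticity, $v$ converges locally in $H^{k+1}$ to a solution on Kerr, at a frequency with $\Im\omega\ge0$. Suppose the limit, still called $v$, is nonzero. By Fatou's lemma it is in $H^{k+1}$ up to $r_+$, and
\begin{equation}\label{fin}
\int x^{\beta-1}\big(|L^nv|^2+x^2|L^{n+1}v|^2\big)<\infty\quad\text{near }x=0.
\end{equation}

On the mode $m$, the operator $\A(\omega)$ is a bounded perturbation of $-\Delta_{\Sp}$, whose eigenvalues are simple with gaps tending to infinity. So its finite rank spectral projections sum to the identity \cite[Theorem V.4.15a]{Kato}. Apply one that does not annihilate $v$, and then a suitable power of its nilpotent part. We may thus assume that $v$ is separated. By \eqref{nf} the indicial roots at $r_+$ are $0$ and a number with real part at most $s\le k$. Hence $v$ is smooth at $r_+$.

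Let $\omega\ne0$. At the irregular singular point $r=\infty$, every solution that is not outgoing has $|L^{n+1}v|\gtrsim r^{2(s+n+1)}$. This contradicts \eqref{fin}, since $\beta<4(s+n)+2$. So $v$ is outgoing, which contradicts Theorem \ref{whiting}.

Let $\omega=0$. In ingoing coordinates the radial function $\psi=\Delta^sR$ solves
\[
\Delta\psi''+\big((1-s)\Delta'+2iam\big)\psi'+\big(s(s-1)-\ell(\ell+1)\big)\psi=0.
\]
Its derivative $U$ of order $\ell+s+1$ solves $\Delta U'+((\ell+1)\Delta'+2iam)U=0$. So $|U|=C\Delta^{-\ell-1}$, and smoothness forces $U=0$. Thus $\psi$ is a polynomial. The exponents at infinity are $s+\ell$ and $s-\ell-1<0$, so its degree is $s+\ell$. Then $|L^nv|\simeq x^{-\ell-s-n-1}$. Since $\ell\ge s+n$, this again contradicts \eqref{fin}.
\end{proof}

\subsection{Unbounded frequencies}

Now let $h=|(\sigma,m)|^{-1}\to0$ and $h(\sigma,m)\to(\hat\sigma,\hat m)$. Put $w=h^{-k-1}v$, so that $h^2P(\omega)w=o(h)$ in $L^2_{\rm loc}$.

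The elliptic operator above has a semiclassical characteristic set that is compact over $J$. Split $v$ by a microlocal cutoff equal to $1$ near this set, and use a parametrix on the remainder. For $J\Subset J'$ and $Y\in\{1,h\p_r,\varrho\}$ this gives
\begin{equation}\label{ell}
\|Yv\|_{H^{k+1}(J)}\les h^{-k-1}\big(\|Yv\|_{L^2(J')}+h\|v\|_{L^2(J')}\big)+\|P(\omega)v\|_{H^k(J')}.
\end{equation}
The same splitting shows that no mass of $w$ escapes to infinite frequency.

We consider two cases:
\begin{enumerate}
\item[(a)] $\|v\|_{k+1,\beta}\les1$;
\item[(b)] $(\sigma,m)\in\C_1$ and $\|\varrho v\|_{H^{k+1}(I)}\les1$.
\end{enumerate}
In case (a), $w$ is locally bounded in $L^2$. In case (b), $w$ is $O(h^{-1})$ and is microlocally bounded off $\{\varrho=\xi_r=0\}$, a set that meets $\{p=0\}$ only in $\Gamma$. So $w$ has a semiclassical measure $\mu$ \cite[Chapter 5]{Zw}, defined off this set in case (b). From now on all symbols are those of Kerr, evaluated at $(\hat\sigma,\hat m)$.

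Write $h^2P(\omega)=P_1+ihP_2$ with $P_1,P_2$ symmetric, and let $q$ be the principal symbol of $P_2$. Then $\mu$ is supported in $\{p=0,\ \xi_\varphi=\hat m\}$, and for all test symbols $b$
\begin{equation}\label{transport}
\int(H_pb+2qb)\,d\mu=0.
\end{equation}
In particular the support of $\mu$ is invariant under the flow. On $I'$, with density $dr\,d\Sp$, we have $q=sW/\Delta+\gamma Q$.

\begin{lemma}\label{high}
The measure $\mu$ is supported in $\Gamma_+$. In case (a) the same holds with $P^\sharp$ and $\beta+2$ in place of $P$ and $\beta$.
\end{lemma}

\begin{proof}
By Lemma \ref{trap}, it suffices to show that $\mu$ does not charge the orbits that come from an end where $K\ne0$. Use the coordinate $y$ of Lemma \ref{form} and the density $dy\,d\Sp$. Let $i\xi$ be the symbol of $L$. Then $p=-D\xi^2+2K\xi-\lambda$ and $H_p\xi=\xi(D'\xi-2K')$. By \eqref{nf},
\[
q=\varsigma H_p\log|\xi|-\gamma H_p\tau+O(1).
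\]
For $P^\sharp$ the same formula holds with $\varsigma+1$.

For bounded $\lambda$ and $y$ near the end, the characteristic set has two separate branches. On the incoming one, $|\xi|\simeq1/D$ and $|H_py|\simeq1$, and $H_py$ has the sign of $H_p\tau$. Let $b_0\ge0$ be a cutoff in $\lambda$, restricted to this branch. Let $\mathfrak m$ be the pushforward of $|H_py||\xi|^{-2\varsigma}b_0\mu$ to the $y$-axis.

Test \eqref{transport} with $b=\chi(y)|\xi|^{-2\varsigma}b_0$, where $\chi\ge0$. Since $\gamma\ge0$, we get $\mathfrak m'\le C\mathfrak m$. So $e^{-Cy}\mathfrak m$ is nonincreasing. Either $\mathfrak m=0$, or its density is bounded below near the end.

At the event horizon, the bound on $\B^k_\beta[v]$ gives $\int|\xi|^{2k+2}d\mu<\infty$, that is
\[
\int\Delta^{-2(k+1+\varsigma)}\,d\mathfrak m<\infty.
\]
At the far end $\hat\sigma\ne0$, and the bound gives $\int x^{\beta+1}|\xi|^{2n+2}d\mu<\infty$, that is
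\[
\int x^{\beta+1-4(n+1+\varsigma)}\,d\mathfrak m<\infty.
\]
By admissibility neither weight is integrable with respect to $dy$. This remains true for $(\varsigma+1,\beta+2)$. Hence $\mathfrak m=0$.
\end{proof}

\section{Proof of Theorem \ref{gap}}\label{s6}

\subsection{The resolvent estimate}

By orthogonality we may work with one azimuthal mode. Suppose \eqref{res} fails along a sequence $\Lambda\to0$, with $\|v\|_{k+1,\beta}=1$ and $\|P(\omega)v\|_{k+1,\beta}\to0$. By \eqref{e2}, a contradiction follows once $v\to0$ in $H^{k+1}(J)$. For bounded frequencies this is Lemma \ref{low}. Otherwise, by \eqref{ell}, we must show $\mu=0$. This follows from Lemma \ref{high} unless $\Gamma\ne\emptyset$, in which case eventually $(\sigma,m)\in\C_1$.

\emph{Step 1: $\mu$ is carried by $\Gamma$.} Let $b=e^{-C|\varrho|}\chi(|\varrho|)$, where $\chi$ is a nonincreasing cutoff with small support and $\chi=1$ near $0$. This Lipschitz symbol is allowed in \eqref{transport} by approximation. Let $\iota=-\operatorname{sgn}\hat\sigma$, which is the sign of $H_p\tau$. On $\Gamma_+$ we have $\iota H_p|\varrho|\simeq|\varrho|$, and $\iota q\les|\varrho|$ by \eqref{signs}. For large $C$, therefore,
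\[
\iota(H_pb+2qb)\le-|\varrho|b\quad\text{on }\Gamma_+.
\]
So $\mu$ vanishes on $\Gamma_+\setminus\Gamma$ near $\Gamma$, and hence on all of $\Gamma_+\setminus\Gamma$.

\emph{Step 2: $\|Gv\|_{k+1,\beta+2}\les1$.} By Lemma \ref{G}, $P^\sharp(\omega)Gv$ is bounded in $\|\cdot\|_{k,\beta+2}$. Suppose $\|Gv\|_{k+1,\beta+2}\to\infty$, and normalize $Gv$ in this norm. By Lemma \ref{high}, the resulting measure is supported in $\Gamma_+$. There the new subprincipal symbol is $q+B'$, and $\iota B'<0$ near $r_0$. With $b$ as in Step 1,
\[
\iota\big(H_pb+2(q+B')b\big)\les-b,
\]
so this measure vanishes. This contradicts \eqref{e3}, whose last term is $O(h)$.

\emph{Step 3.} By Step 2, both $w$ and $Gw$ are bounded in $L^2(I)$. Since
\[
\p_x\|w\|^2_{L^2(\Sp)}=2\Re\langle Gw,w\rangle_{L^2(\Sp)},
\]
the function $\|w\|_{L^2(\Sp)}$ is uniformly bounded on $I$. Hence $\mu(\{r=r_0\})=0$, and so $\mu=0$. This proves \eqref{res}.

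If $\gamma_0$ is large, the local estimate excludes modes with $\Im\omega>\gamma_0$. So there are no modes with $\Im\omega\ge-c\kappa$.

\subsection{Optimality}

Let $\omega=-i(|s|+1)\kappa$, and let $Y$ be a spherical harmonic of degree $|s|$. The function $(x+\kappa)^{-|s|-s-1}Y$ solves the homogeneous equation \eqref{dS} with $\varsigma=s$. Let $v$ be a cutoff of it to $\{x\le x_0\}$. By \eqref{far}, $P(\omega)v$ consists of cutoff errors and terms $O(x)(x\p_x)^{\le2}v$. Since $\beta<2(|s|+s+n+1)$, the norm $\|v\|_{k+1,\beta}$ is concentrated at $x\simeq\kappa$. Hence $\|P(\omega)v\|_{k+1,\beta}=o(\|v\|_{k+1,\beta})$ as $\Lambda\to0$. \qed

\subsection{The forward problem}

\begin{proposition}\label{forward}
Let $c,k$ be as in Theorem \ref{gap}. Let $\psi$ be smooth and vanish for $\tau\le0$, and let $F=P\psi$ have compact support. Then
\[
\int e^{2c\kappa\tau}\|\psi\|_{k+1,\beta}^2\,d\tau\les\int e^{2c\kappa\tau}\|F\|_{k+1,\beta}^2\,d\tau.
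\]
\end{proposition}

\begin{proof}
Choose $\gamma_0$, independently of $\Lambda$, above the growth rate of $\E^{k+2}_\beta$. Fix $\Lambda$ and $m$. Let $\mathcal X$ be the closure of the smooth functions of mode $m$ in the norm $\|v\|_{H^{k+2}(X)}+\|P(0)v\|_{H^{k+1}(X)}$. The operator $P(\omega)-P(0)$ has order one, so $P(\omega):\mathcal X\to H^{k+1}(X)$ is a holomorphic family.

Combine \eqref{e2} at order $k+1$, ellipticity on $J$, and \eqref{res}. This gives $\|v\|_{\mathcal X}\le C\|P(\omega)v\|_{H^{k+1}}$, locally uniformly in the strip $-c\kappa\le\gamma\le\gamma_0$. For $\gamma=\gamma_0$ the range contains all smooth functions, as one sees by taking Laplace transforms of forward solutions. By the method of continuity, $P(\omega)$ is invertible throughout the strip.

Thus $\hat\psi=P(\omega)^{-1}\hat F$ extends holomorphically to the strip. By \eqref{res} it decays rapidly as $|\sigma|\to\infty$. We shift the contour to $\gamma=-c\kappa$, apply Plancherel's theorem, and sum over $m$.
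\end{proof}

\section{Morawetz estimate}\label{s7}

In this section $\omega=\sigma$ is real. On $I'$ a prime denotes $\p_r$, and inner products are taken with respect to $dr\,d\Sp$ and are linear in the first slot.

\subsection{The trapping region}

\begin{lemma}\label{mor}
Let $(\sigma,m)\in\C_2$, $|\sigma|\ge\frac12$ and $F=P(\sigma)u$.
\begin{enumerate}
\item For every cutoff $\eta(\varrho)\ge0$ with sufficiently small support near $0$,
\begin{equation}\label{m1}
\begin{aligned}
&C^{-1}\!\int\eta\big(|u'|^2+\sigma^2\varrho^2|u|^2\big)-\int\eta'\sigma\Delta\Im(u'\bar u)-C\int|\eta'||u'|^2\\
&\qquad\le\sigma\Im\langle F,\eta u\rangle+C_\eta\int_{\operatorname{supp}\eta}\big(|u|^2+|F|^2\big),
\end{aligned}
\end{equation}
where $C$ does not depend on $\eta$.
\item If $u$ is compactly supported in $I'$ and $\mathfrak d^2=\int|u'|^2+\sigma^2\varrho^2|u|^2+|u|^2$, then
\begin{equation}\label{m2}
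|\sigma\Im\langle F,u\rangle|\les\mathfrak d^2+\mathfrak d\|F\|_{L^2}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
On $I'$ we have $P(\sigma)=\p_r\Delta\p_r+K^2/\Delta+isW/\Delta+V(r)-\A(\sigma)$. Here $V$ is real and bounded, and $\A(\sigma)$ is symmetric and independent of $r$. For real $f(r)$, integration by parts gives
\begin{align*}
\sigma\Im\langle F,\eta u\rangle&=\int-\eta'\sigma\Delta\Im(u'\bar u)+\eta\frac{s\sigma W}\Delta|u|^2,\\
-\Re\langle F,2fu'+f'u\rangle&=\int(2\Delta f'-\Delta'f)|u'|^2+\frac{fKW}{\Delta^2}|u|^2+\frac{2sfW}\Delta\Im(u\bar u')+O_f(|u|^2).
\end{align*}
Add the two identities with $f=\eta\,(A\varrho-s\sigma\Delta/K)$. The terms in $s\sigma W|u|^2/\Delta$ cancel. If $A|\varrho|\le1$ on the support of $\eta$, then $|f|\les\eta$. By \eqref{signs}, the remaining terms are bounded below by $C^{-1}A\eta(|u'|^2+\sigma^2\varrho^2|u|^2)$, up to errors $C\eta(|u'|^2+|\sigma\varrho||u||u'|)$ and $C|\eta'||u'|^2$. Taking $A$ large gives \eqref{m1}.

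For \eqref{m2}, take $\eta=1$ and $f=\sigma\Delta/K$. The second identity then bounds $\int\sigma W|u|^2/\Delta$, and we insert this bound in the first.
\end{proof}

Put $\tilde\varrho=\varrho$ if $(\sigma,m)\in\C_1$ and $|\sigma|\ge1$, and $\tilde\varrho=1$ otherwise. Let $\chi_I(r)$ be supported in the interior of $I'$ and equal to $1$ near $I$. With $b=\vartheta^2\sigma^{2k+1}$, define
\[
\N[v]=\B^k_\beta[v]+\|\tilde\varrho v\|^2_{H^{k+1}(I)},\qquad\Phi[v]=b\,\Im\langle P(\sigma)v,\chi_Iv\rangle.
\]
Let $\N_J$ be the part of $\N$ over $r\in J$. The point of the next estimate is that $\Phi$ appears without an absolute value.

\begin{proposition}\label{morf}
For every $\varepsilon>0$ there are $C>0$ and a compact $J'\subset(r_+,\infty)$ such that, for small $\Lambda$ and all $v$ of mode $m$,
\[
\N_J[v]\le\varepsilon\N[v]+C^2\|P(\sigma)v\|^2_{H^k(J')}+C\,\Phi[v].
\]
\end{proposition}

\begin{proof}
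Suppose not. Then there is a sequence with $\Lambda\to0$, $C\to\infty$ and $J'$ exhausting $(r_+,\infty)$, such that $\N[v]=1$ and
\[
1\ge\N_J[v]>\varepsilon+C^2S+C\Phi,\qquad S=\|P(\sigma)v\|^2_{H^k(J')}.
\]
We have $\Phi\gtrsim-(1+S)$. This follows from Cauchy-Schwarz if $\tilde\varrho=1$, and from \eqref{m1} otherwise. Hence $S\to0$ and $\limsup\Phi\le0$. It remains to show $\N_J[v]\to0$.

For bounded frequencies this is Lemma \ref{low}. For unbounded frequencies with $\tilde\varrho=1$, we are in case (a) and $\Gamma_+=\emptyset$. Then Lemma \ref{high} and \eqref{ell} apply.

Otherwise we are in case (b). The inequality $\|\chi_Iv\|^2\le2\|\varrho\chi_Iv\|\,\|(\chi_Iv)'\|$ gives $\sigma^{2k}\|v\|^2_{L^2(I)}\to0$. Take $\eta$ even, nonincreasing in $|\varrho|$, and equal to $1$ near $0$. Multiply \eqref{m1} by $\sigma^{2k}$. The right side becomes $\Phi+o(1)$, because $\chi_I-\eta$ vanishes near $r_0$. The two terms containing $\eta'$ converge to
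\[
\hat\sigma^{2k}\int\big(-\eta'\hat\sigma\Delta\xi_r-C|\eta'|\xi_r^2\big)d\mu.
\]
By Lemma \ref{high}, $\mu$ is supported in $\Gamma_+$, where $\hat\sigma\varrho\xi_r\ge0$ and $|\xi_r|\simeq|\varrho|$. If $\eta$ has small support, the limit is therefore $\gtrsim\int|\eta'||\xi_r|d\mu$. We conclude that
\[
\sigma^{2k}\int\eta\big(|v'|^2+\sigma^2\varrho^2|v|^2\big)\to0,\qquad\int|\eta'||\xi_r|\,d\mu=0.
\]
Every orbit in $\Gamma_+\setminus\Gamma$ crosses $\{\eta'\ne0\}$, so $\mu=0$. Now \eqref{ell} gives $\N_J[v]\to0$.
\end{proof}

\subsection{The integrated estimate}

Let $\psi,F$ be as in Theorem \ref{main}, and let $\I$ be the right side of its estimate. By causality we may assume that $F$ vanishes for large $\tau$. Let $\chi_0(\tau)$ equal $0$ for $\tau\le0$ and $1$ for $\tau\ge1$, and put $\tilde\psi=\chi_0\psi$.

By Proposition \ref{forward}, used at a higher order, $\tilde\psi\in L^2_\tau H^{k+2}$. So we may take Fourier transforms in $(\tau,\varphi)$. Let $\mathbf N$ and $\mathbf N_J$ be the integrals of $\N$ and $\N_J$ over $(\sigma,m)$. Both are finite.

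Apply Proposition \ref{ends} to $(1-\chi_I)\psi$, and the local estimate on $[0,1]$. All error terms lie over $J\setminus I$, so
\begin{equation}\label{out}
\mathbf N+\sup_\tau\E^k_\beta[(1-\chi_I)\psi]+\int_0^\infty\mathbf F^k_\beta[\psi]\le C_1(\I+\mathbf N_J).
\end{equation}

Below, $\mathsf H^k$ and $(\cdot,\cdot)$ denote the Sobolev norm and the inner product on $\mathbb R\times I'\times\Sp$, and $\Op$ denotes Fourier multipliers in $(t,\phi)$. For every $u$,
\begin{equation}\label{src}
|(\chi_IP\tilde\psi,\Op(b)u)|\les\I^{1/2}\big(\|u\|_{\mathsf H^k}+\|u\|_{\mathsf H^{k+1}(-1<t<2)}\big).
\end{equation}
Indeed, $P\tilde\psi=\chi_0F+[P,\chi_0]\psi$. The first term is bounded by $\I^{1/2}$ in $\mathsf H^{k+1}$. The second is bounded by $\I^{1/2}$ in $\mathsf H^k$ and is supported in $0\le t\le1$. For it we insert a cutoff in $t$, whose commutator with $\Op(b)$ has order $2k$.

By \eqref{src} and the local estimate, the integral of $\Phi$ over $(\sigma,m)$ is $O(\I+\I^{1/2}\mathbf N^{1/2})$. Integrate Proposition \ref{morf} with $\varepsilon=1/(2C_1)$, and insert the result in \eqref{out}. This gives
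\begin{equation}\label{iled}
\mathbf N+\sup_\tau\E^k_\beta[(1-\chi_I)\psi]+\int_0^\infty\big(\B^k_\beta[\psi]+\mathbf F^k_\beta[\psi]\big)\les\I.
\end{equation}

\section{Energy estimate}\label{s8}

To finish the proof of Theorem \ref{main}, we bound the energy over $I'$. Fix $T\ge3$ and let $\mathcal E=\sup_{0\le\tau\le T}\E^k_\beta[\psi]$. For $2\le\tau_0\le T-1$, let $\chi(t)$ be a translate of a fixed cutoff, equal to $1$ for $t\le\tau_0$ and to $0$ for $t\ge\tau_0+1$. We choose it so that $-\chi\chi'=\zeta^2$ with $\zeta$ smooth. Put
\[
v=\chi_I\tilde\psi,\qquad u=\chi v,\qquad\mathcal R=\I+\I^{1/2}\mathcal E^{1/2}.
\]

Commuting a multiplier with $\chi$ or $\zeta$ gains one order, uniformly in $\tau_0$. So \eqref{iled} gives
\[
\|u\|^2_{\mathsf H^k}+\|\p_ru\|^2_{\mathsf H^k}+\|\Op(\vartheta\varrho\sigma^{k+1})u\|^2_{L^2}\les\I,\qquad\|Pu\|^2_{\mathsf H^k}\les\I+\mathcal E.
\]
Multiply \eqref{m2} by $\vartheta^2\sigma^{2k}$ and integrate over $(\sigma,m)$. We get $|\Im(Pu,\Op(b)u)|\les\mathcal R$.

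On the other hand,
\[
Pu=\chi\chi_IP\tilde\psi+\chi[P,\chi_I]\tilde\psi+i\chi'\Op(Q)v+O(|\chi'|+|\chi''|)v.
\]
The first term contributes $O(\I)$, as in \eqref{src}. The second contributes $O(\I)$ because it is supported over $I'\setminus I$. The last contributes $O(\mathcal R)$. In the third we commute $\chi$ and $\zeta$ with the multipliers. Each commutator term is bounded by $\|v\|_{\mathsf H^k}(\mathcal E^{1/2}+\|v\|_{\mathsf H^k})$, so
\[
\Im\big(i\chi'\Op(Q)v,\Op(b)\chi v\big)=-\big(\Op(Qb)\zeta v,\zeta v\big)+O(\mathcal R).
\]
By \eqref{signs}, $Qb\gtrsim\vartheta^2|(\sigma,m)|^{2k+2}$. On the support of $1-\vartheta$ we have $\tilde\varrho=1$, so \eqref{iled} gives $\|\Op(1-\vartheta)\zeta v\|^2_{\mathsf H^{k+1}}\les\I$. Altogether,
\[
\|\p_t^{k+1}(\zeta v)\|_{L^2}^2+\|\p_\phi^{k+1}(\zeta v)\|_{L^2}^2\les\mathcal R.
\]

For large $C$ the operator $P+C(\p_t^2+\p_\phi^2)$ is elliptic over $I'$, and $\|P(\zeta v)\|^2_{\mathsf H^{k-1}}\les\I$. Hence $\|\zeta v\|^2_{\mathsf H^{k+1}}\les\mathcal R$. Together with \eqref{iled} this gives $\int\zeta^2\,\E^k_\beta[\psi]\,d\tau\les\mathcal R$. Since $\int\zeta^2=\frac12$, the local estimate yields $\E^k_\beta[\psi](\tau_0+1)\les\mathcal R$.

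Taking the supremum over $\tau_0$, and using the local estimate on $[0,3]$, we find $\mathcal E\les\I+\I^{1/2}\mathcal E^{1/2}$. So $\mathcal E\les\I$, independently of $T$. This proves Theorem \ref{main}. \qed

\begin{remark}\label{unw}
Let $n=0$, $\beta<2$ and $0<\delta\le\min(\beta,2-\beta)$. The weights used in \cite{FST} for the basic energy and Morawetz norms can then be added. Let $w=Z^iL^j\psi$ with $i+j\le k$, cut off to small $x$. Then
\[
\sup_\tau\int x^{2j}|Zw|^2+\iint x^{2j+\delta-1}|\p_\tau w|^2\les\I+\int_{\tau=0}x^{2j}|Zw|^2.
\]
To see this, use the multiplier identity with $f=\varsigma=V_0=0$ and $g=x^{2j}(1+x^\delta)$. The bulk term contains $g'|\K w|^2$, and $\mathbf J^\tau\gtrsim g|Zw|^2-Cg(x^2|Lw|^2+|w|^2)$. By \eqref{comm} and Theorem \ref{main} we have $\iint x^{\beta_j-1}|\Box w|^2\les\I$, which handles the source since $g^2/g'\les x^{\beta_j-1}$. The remaining errors are bounded by Theorem \ref{main} and \eqref{hardy}.
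\end{remark}

\section{Proof of the corollaries}\label{s9}

\subsection{Proof of Corollary \ref{decay}}

\emph{Polynomial decay.} From the definitions, $\E^k_{\beta+1}\les\B^{k+1}_\beta$. So for $\tau\ge1$, Theorem \ref{main} provides $\tau'\in[\tau,2\tau]$ with $\E^k_{\beta+1}(\tau')\les\tau^{-1}\E^{k+1}_\beta(\tau)$. Let $0\le\theta\le1$ with $\beta+\theta$ admissible. H\"older's inequality and Theorem \ref{main} give
\[
\E^k_{\beta+\theta}(2\tau)\les\E^k_{\beta+\theta}(\tau')\les\tau^{-\theta}\E^{k+1}_\beta(\tau).
\]
Finitely many iterations give the factor $(1+\tau)^{-(\beta'-\beta)}$.

\emph{Exponential decay.} We may take $k$ large. Apply Proposition \ref{forward} to $\chi_0(\kappa\tau)\psi$. Since $x\gtrsim\kappa$, the source satisfies $\|F\|^2_{k+1,\beta}\les\kappa\,\E^{k+1}_\beta$, and it is supported in $0\le\tau\le\kappa^{-1}$. By Theorem \ref{main},
\[
\int_{1/\kappa}^\infty e^{2c\kappa\tau}\|\psi\|^2_{k+1,\beta}\,d\tau\les\E^{k+1}_\beta(0).
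\]
Also $\kappa\E^k_\beta\les\|\psi\|^2_{k+1,\beta}$. For $\tau\ge2/\kappa$, Theorem \ref{main} therefore gives
\[
\E^k_\beta(\tau)\les\kappa\int_{\tau-1/\kappa}^\tau\E^k_\beta\les e^{-2c\kappa\tau}\E^{k+1}_\beta(0).
\]
For $\tau\le2/\kappa$ this bound follows from Theorem \ref{main} alone.

Finally choose $c<c'<|s|+1$. We use polynomial decay on $[0,(1-c/c')\tau]$, and exponential decay with $c'$ and $\beta'$ on the rest of $[0,\tau]$. \qed

\subsection{Proof of Corollary \ref{conv}}

The Kerr-de Sitter domain is contained in the Kerr domain, on which $\psi^0$ is smooth up to $x=0$. By Lemma \ref{form},
\[
P^\Lambda(\psi^\Lambda-\psi^0)=(P^0-P^\Lambda)\psi^0=:F,
\]
where $P^0-P^\Lambda$ is $\Lambda$ times a second order operator with uniformly smooth coefficients. Let $\mathbf d$ be the norm of the data in the statement. Solving the two equations for the $\tau$-derivatives at $\tau=0$ gives
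\[
\E^k_\beta[\psi^\Lambda-\psi^0](0)\les\Lambda^2\mathbf d^2,\qquad\E^{k+3}_{\beta-4\theta}[\psi^\Lambda](0)\les\mathbf d^2.
\]

By the local estimate, $\psi^\Lambda\to\psi^0$ in every energy norm on bounded time intervals. Theorem \ref{main} and Fatou's lemma then give $\int_0^\infty\|\psi^0\|^2_{k+3,\beta-4\theta}\,d\tau\les\mathbf d^2$. Two derivatives $\p_x$ cost at most a factor $x^{-2}$, and $x\gtrsim\kappa$. Hence
\[
\|F\|^2_{k+1,\beta}\les\Lambda^2\kappa^{4\theta-4}\|\psi^0\|^2_{k+3,\beta-4\theta}\les\Lambda^{2\theta}\|\psi^0\|^2_{k+3,\beta-4\theta}.
\]
Theorem \ref{main}, applied to $\psi^\Lambda-\psi^0$, completes the proof. \qed

\end{document}
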